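\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{que}[thm]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\lead}{in}

\title[Exponential regulators and cycle complexity]{Exponential regulators and cycle complexity in covers of hyperbolic $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct finite covers of a closed arithmetic hyperbolic $3$-manifold whose injectivity radii tend to infinity and whose regulators grow exponentially with the volume. We also show that every closed hyperbolic $3$-manifold has finite covers, with injectivity radii tending to infinity, in which surfaces of nearly exponential genus are needed to span the second homology. This answers the Benjamini--Schramm form of a question of Bergeron, \c{S}eng\"un and Venkatesh.
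\end{abstract}

\maketitle

\section{Introduction}

The complexity of the second homology of a closed oriented hyperbolic $3$-manifold $M$ can be measured in two ways. The first is topological: the {\it cycle complexity} $g(M)$ is the least $g$ such that $H_2(M;\Q)$ is spanned by continuous images of closed oriented surfaces of genus at most $g$. The second is analytic: the {\it regulator} $\Reg(M)$ is the covolume of the lattice $H_2(M;\Z)\cong H^1(M;\Z)$ for the $L^2$-norm on harmonic $1$-forms.

Both numbers arise in the study of homological torsion growth (\cite{BV,BSV}). By the Cheeger--M\"uller theorem, the analytic torsion of $M$ computes the product
$$|\mathrm{Tor}\,H_1(M;\Z)|\cdot\Reg(M)^2/\vol(M).$$
So the growth of the torsion can be read from the spectrum only when the regulator is subexponential in the volume.

In \cite{BSV}, Bergeron, \c{S}eng\"un and Venkatesh conjectured that $g$ is bounded by a polynomial in the volume on the congruence covers of a fixed arithmetic manifold. They showed that this bound, together with a bound on Betti numbers, makes the regulator subexponential. To test the role of arithmetic, they asked the following (\cite[Section 1.4]{BSV}).

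\begin{que}\label{complexity}
Is there a sequence of hyperbolic $3$-manifolds, with injectivity radii bounded below, whose cycle complexity grows faster than any power of the volume? Can the sequence be taken to converge to $\HH$ in the sense of Benjamini--Schramm?
\end{que}

Here Benjamini--Schramm convergence means that, for every $R$, the proportion of points with injectivity radius less than $R$ tends to $0$. It is the setting in which the analytic torsion is expected to approximate the $L^2$-torsion.

In \cite[Theorem 1.5]{BD2}, Brock and Dunfield answered the first half of Question \ref{complexity}, with exponential growth. They glue two fixed manifolds by high powers of a pseudo-Anosov map. Most of the volume then lies in a product region of fixed genus, so their examples do not converge to $\HH$. As far as we know, the second half has remained open, and so has the corresponding question for regulators.

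\begin{que}\label{regulator}
Suppose that finite covers of a fixed closed hyperbolic $3$-manifold converge to $\HH$ in the sense of Benjamini--Schramm. Can their regulators grow exponentially with the volume?
\end{que}

Subexponential estimates for regulators of abelian covers were obtained by L\^e (\cite{Le}). For more general covers, the computations in \cite{Se,BD1} suggest that the regulator is not negligible; see the discussion in \cite[Section 8]{ABB}.

We answer both questions affirmatively. Let $\Gamma$ be the group generated by the reflections in the faces of the right-angled dodecahedron in $\HH$. It is an arithmetic lattice.

\begin{thm}\label{main}
Let $M$ be a closed oriented hyperbolic $3$-manifold commensurable with $\Gamma\backslash\HH$. There is a constant $c>0$ such that, for any positive function $\omega$ tending to infinity, $M$ has a sequence of finite covers $M_j$ with the following properties.
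\begin{enumerate}
\item The injectivity radius of $M_j$ tends to infinity.
\item $\Reg(M_j)\geq \exp\big(c\vol(M_j)\big)$.
\item $g(M_j)\geq\exp\big(\vol(M_j)/\omega(\vol(M_j))\big)$.
\end{enumerate}
\end{thm}

The statement about cycle complexity extends to all commensurability classes.

\begin{cor}\label{every}
For any closed oriented hyperbolic $3$-manifold and any positive function $\omega$ tending to infinity, there is a sequence of finite covers satisfying (1) and (3).
\end{cor}

In particular, over every closed arithmetic manifold, the conjecture of \cite{BSV} becomes false if non-congruence covers are allowed, even with injectivity radius tending to infinity. We do not claim that our covers are regular, and we do not settle the small regulator conjecture for chains of normal subgroups (\cite[Chapter 6]{Ka}).

To prove Theorem \ref{main}, we find covers of large injectivity radius that contain a totally geodesic surface whose Alexander module has exponentially large Mahler measure, with a rate independent of the injectivity radius. We then double a long piece of the infinite cyclic cover along its boundary. As in \cite{BD2}, the complexity of the cohomology comes from a high power of a fixed linear map.

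\section{Preliminaries}\label{preliminary}

This section collects the facts we need about lattices of cohomology classes, Alexander polynomials and the Mahler measure, and describes a co-orientation of the dodecahedral tiling. We write $\sys$ for the length of a shortest closed geodesic, which is twice the injectivity radius.

\subsection{Lattices of Cohomology Classes}

Let $\|\cdot\|$ be the $L^2$-norm on harmonic $1$-forms. For a closed oriented hyperbolic $3$-manifold $M$, there is a constant $C$ such that, on every finite cover of $M$,
\begin{equation}\label{norms}
\sup|\alpha|\leq C\|\alpha\|\qquad\text{and}\qquad\|\alpha_S\|\leq C\cdot\mathrm{genus}(S).
\end{equation}
Here $\alpha$ is any harmonic $1$-form, and $\alpha_S$ is the harmonic form dual to the image of a closed oriented surface $S$. See \cite[Theorem 4.1]{BD2} and \cite[Proposition 4.1]{BSV}.

For a subgroup $L$ of the first integral cohomology, $\covol(L)$ denotes its covolume in its real span, with $\covol(0)=1$. The next lemma will allow us to ignore the part of the cohomology that we do not control.

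\begin{lem}\label{sublattice}
Given $M$ and $\epsilon>0$, there is $R_0$ such that $\covol(L)\geq e^{-\epsilon\vol(M')}$ for every finite cover $M'$ of $M$ with $\sys(M')\geq R_0$ and every subgroup $L<H^1(M';\Z)$.
\end{lem}

\begin{proof}
Lift a fixed smooth triangulation of $M$ to $M'$. Let $v$ be the number of vertices and let $l$ be the rank of $L$. Define the combinatorial norm of a class to be the least $\ell^2$-norm of a real cocycle representing it, and let $\covol'$ be the associated covolume. Integrating harmonic forms over edges and using local elliptic estimates, we see that this norm is at most $C'\|\cdot\|$, where $C'$ depends only on $M$. So $\covol(L)\geq (C')^{-l}\covol'(L)$.

Consider the integer matrix with columns indexed by edges, whose rows are the coboundaries of $v-1$ of the vertices and $l$ cocycles representing a basis of $L$. By Kirchhoff's theorem, the Gram determinant of the rows is $\kappa\cdot\covol'(L)^2$, where $\kappa$ is the number of spanning trees. By the Cauchy--Binet formula, it is at least the number of bases among the columns. Each spanning tree gives an independent set of columns, so it extends to a basis, and a basis contains at most $\binom{v-1+l}{l}$ spanning trees. Therefore
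$$\covol(L)\geq (C')^{-l}\binom{v-1+l}{l}^{-1/2}.$$

The first $L^2$-Betti number of $M$ vanishes, so $b_1(M')/\vol(M')\to0$ as $\sys(M')\to\infty$ (\cite[Theorem 9.2]{Fa}). Since $l\leq b_1(M')$ and $v$ is proportional to $\vol(M')$, the lemma follows.
\end{proof}

\subsection{Alexander Polynomials and Torsion}

Let $N$ be a closed oriented $3$-manifold and let $\Lambda=H_1(N;\Z)/\mathrm{Tor}$. For a finite CW-pair $(B,B')$ in $N$, let $\tau(B,B')$ be the Reidemeister torsion of $C_*(B,B';\Z[\Lambda])$ over the fraction field of $\Z[\Lambda]$. It is set to be $0$ if the complex is not acyclic over this field. All equalities between torsions are up to multiplication by $\pm\Lambda$. Our convention is that a pair with cells only in dimensions $1$ and $2$ has torsion $\det\partial_2$.

The following results are due to Milnor and Turaev (see \cite{Tu1,Tu2}).

\begin{thm}\label{turaev}
Suppose that $b_1(N)\geq2$. Then $\tau(N)$ is the multivariable Alexander polynomial $\Delta_N\in\Z[\Lambda]$. Let $(t,u_1,\dots,u_s)$ be a basis of $\Lambda$, and suppose that $\Delta_N(t,\zeta)\neq0$ for some $\zeta\in(\C^*)^s$. Then $H_1(N;\C[t^{\pm1}])$, twisted by $u_i\mapsto\zeta_i$, is a torsion module whose order is divisible by $\Delta_N(t,\zeta)$.
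\end{thm}

For a homomorphism $w:\Lambda\to\Z$ and a nonzero $f\in\Z[\Lambda]$, the {\it leading part} $\lead_w f$ is the sum of the terms of $f$ on which $w$ is largest. It is multiplicative, so it extends to fractions.

\begin{lem}\label{height}
Let $C=C_*(B,B';\Z[\Lambda])$. Suppose that each cell of the $\Lambda$-cover has an integer height, that $h\in\Lambda$ raises heights by $w(h)$, and that the boundary map does not raise heights. Let $C^0$ be the complex obtained by keeping only the terms of the boundary map that preserve height. If $\tau(C^0)\neq0$, then $\tau(C)\neq0$ and $\lead_w\tau(C)=\tau(C^0)$.
\end{lem}

\begin{proof}
The torsion of $C^0$ is an alternating product of nonzero minors of its boundary matrices. Each of them is the leading part of the corresponding minor for $C$. So the latter minors are nonzero, and their alternating product is $\tau(C)$.
\end{proof}

\subsection{The Mahler Measure}

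For a nonzero Laurent polynomial $f$ in several variables, let $m(f)$ be the mean of $\log|f|$ over the unit torus. It is additive on products. Jensen's formula gives $m(f)\geq m(\lead_wf)$ for every $w$, and $m(f)\geq0$ if $f$ has integer coefficients. We also use the following two facts.
\begin{itemize}
\item On nonzero complex polynomials of bounded degree, $m$ is a continuous function of the coefficients (\cite{Bo}).
\item There is an absolute constant $c_0$ such that $m(\sum a_ix_i)\geq\frac12\log\sum|a_i|^2-c_0$ for every nonzero linear form, in any number of variables (\cite{RTV}).
\end{itemize}

From now on, we fix an integer $k$ with $\log k\geq 3+2c_0$. The estimate in the next lemma follows Barvinok's analysis of the Godsil--Gutman estimator for permanents (\cite{Ba}).

\begin{lem}\label{graph}
Let $\mathcal G$ be a connected directed graph with $\nu$ vertices, each having $k$ incoming and $k$ outgoing edges. Give each edge $e$ its own variable $x_e$, and let $A$ be the $\nu\times\nu$ matrix with entries $A_{vv'}=\sum_{e:v\to v'}\pm x_e$, for any choice of signs. Then $\det(I-A)$ is irreducible over $\Z$, and $m(\det(I-A))\geq\nu$.
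\end{lem}

\begin{proof}
The monomials of $\det(I-A)$ correspond to the vertex-disjoint unions of simple directed cycles, and have coefficients $\pm1$. Since in-degrees equal out-degrees, every edge lies on such a cycle. In a factorization, the factors involve disjoint sets of variables and have constant terms $\pm1$. Two edges with the same tail never occur in one monomial, so they belong to the same factor. The edges of a simple cycle also belong to the same factor, since no nonempty proper subset of them is a union of cycles. As $\mathcal G$ is connected, one factor contains all the variables.

The part of top degree of $\det(I-A)$ is $\pm\det A$. The mean of $|\det A|^2$ over the torus is the permanent of the adjacency matrix of $\mathcal G$. By van der Waerden's inequality, proved by Egorychev and Falikman (see \cite{Eg}), it is at least $k^\nu\nu!/\nu^\nu\geq(k/e)^\nu$.

If $f=\sum_j|\ell_j|^2$ for linear forms $\ell_j$, then concavity of the logarithm and the bound for linear forms give $\int\log f\geq\log\int f-2c_0$. Let $f_i$ be the mean of $|\det A|^2$ over the variables in rows $i+1,\dots,\nu$. As a function of the variables in row $i$, it is such a sum of squares, with mean $f_{i-1}$. So $\int\log f_i\geq\int\log f_{i-1}-2c_0$, and
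$$2m(\det A)\geq\log f_0-2c_0\nu\geq\nu(\log k-1-2c_0)\geq2\nu.$$
\end{proof}

In \cite[Proposition 3.2]{Su}, Sun passes from a multivariable Mahler measure to a one-variable Mahler measure in a finite abelian cover, by substituting roots of unity for all variables but one. We need a quantitative version that also controls the common divisor of the coefficients.

\begin{lem}\label{specialize}
Let $\mathcal R=\Z[u_1^{\pm1},\dots,u_s^{\pm1}]$, let $0\neq D\in\mathcal R$, and let $E\in\mathcal R[t^{\pm1}]$ have coefficients with no common factor in $\mathcal R$. For any $\theta<1$, there are primes $p_1,\dots,p_s$ with the following property. Let $\zeta$ range over the tuples in which $\zeta_i$ is a primitive $p_i$-th root of unity. Then $D(\zeta)\neq0$ for all $\zeta$, the polynomial $q(t)=\prod_\zeta E(t,\zeta)$ has coprime integer coefficients, and $m(q)\geq\theta\, p_1\cdots p_s\, m(E)$.
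\end{lem}

\begin{proof}
For a prime $p$, let $D_p$ and $E_p$ be the products of the specializations of $D$ and $E$ in which $u_s$ is a primitive $p$-th root of unity. They are defined over $\mathcal R'=\Z[u_1^{\pm1},\dots,u_{s-1}^{\pm1}]$. By induction on $s$, it suffices to show that $m(E_p)/p\to m(E)$, and that for large $p$ we have $D_p\neq0$ and the coefficients of $E_p$ have no common factor in $\mathcal R'$. The assertion about $D_p$ is clear.

No specialization $u_s=\xi\in S^1$ kills $E$, since otherwise the minimal polynomial of $\xi$ would divide its coefficients. So the Mahler measure of the specialization is continuous in $\xi$. Its mean is $m(E)$, and $m(E_p)/p$ is a Riemann sum with one term omitted.

Suppose that a prime element $\pi\in\mathcal R'$ divides $E_p$. Then $E$ vanishes when $u_s$ is replaced by some root of the cyclotomic polynomial $\Phi_p$ in an algebraic closure of the fraction field of $\mathcal R'/(\pi)$. The kernel of this specialization is a prime ideal of $\mathcal R$ of height $2$, which contains $\Phi_p(u_s)$ and the ideal $J$ of coefficients of $E$. No prime of height $1$ contains $J$, so the kernel is one of the finitely many minimal primes over $J$. For distinct primes $p$ and $p'$, the polynomials $\Phi_p$ and $\Phi_{p'}$ generate the unit ideal. Hence this happens for only finitely many $p$.
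\end{proof}

\subsection{The Dodecahedral Tiling}\label{tiling}

The translates of the right-angled dodecahedron $P$ under $\Gamma$ tile $\HH$. Each face of the tiling has a type, which is a face of $P$. All faces in one plane have the same type, and distinct planes of the same type are disjoint. The commutator subgroup $\Gamma'$ has index $2^{12}$, is torsion-free, and preserves orientation. We co-orient the planes by the method of states and moves of Jankiewicz, Norin and Wise (\cite{JNW}).

Label the faces of $P$ by triples $(l,i,j)$, with $l\in\Z/3$ and $i,j\in\{+,-\}$. The triple $(l,i,j)$ stands for the vertex $j\frac{1+\sqrt5}{2}e_l+ie_{l-1}$ of the dual icosahedron, where $e_0,e_1,e_2$ are orthonormal. We think of it as an arrow with tail $(l,i)$ and head $(l+1,j)$. Two distinct faces are adjacent exactly when they have the same head, or the head of one is the tail of the other. For $l=0,1,2$, we also write $X_{ij}$, $Y_{ij}$, $Z_{ij}$.

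A {\it state} is a triple $\sigma=(\sigma_0,\sigma_1,\sigma_2)$ of maps $\{+,-\}\to\{+,-\}$, an odd number of which are constant. The six faces $(l,i,\sigma_l(i))$ are called {\it incoming}, and the others {\it outgoing}. The {\it move} at the face $(l,i,j)$ changes the two values $\sigma_l(i)$ and $\sigma_{l+1}(-j)$. It takes states to states, reverses the status of that face, and preserves the status of its five neighbors.

The moves are commuting involutions. So we can give $P$ the state $\sigma^0=(+,\id,\id)$, and give states to the other tiles by applying the corresponding move each time a face is crossed. Co-orient each face towards the tile for which it is incoming. These co-orientations agree along each plane, and they are invariant under $\Gamma'$.

\begin{lem}\label{states}
Let $\sigma$ be a state.
\begin{enumerate}
\item The union of the incoming faces is a disc.
\item A face $(l,i,j)$ meets the union of the other incoming faces in two arcs if
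\begin{equation}\label{critical}
\sigma_{l-1}\text{ is a bijection}\quad\text{and}\quad\sigma_{l-1}(\sigma_{l+1}(j))=-i,
\end{equation}
and in one arc otherwise. In the first case we call it {\it critical}.
\item Call $\sigma$ {\it active} if exactly one $\sigma_l$ is constant. An active state has two incoming and two outgoing critical faces, and the moves at them lead to active states. An incoming and an outgoing critical face are never adjacent, and if we reverse the status of both, the incoming faces still form a disc.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Suppose that $\sigma_l$ is constant. Following incoming arrows from head to tail, we always reach one of the two incoming faces with first index $l$, and these have the same head. So the union of the incoming faces is connected. The same argument applies to the outgoing faces, so both unions are discs.

(2) Put $b=\sigma_{l+1}(j)$. In cyclic order, the neighbors of $(l,i,j)$ are
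$$(l+1,j,b),\quad(l,-i,j),\quad(l+1,j,-b),\quad(l-1,-b,i),\quad(l-1,b,i).$$
The first is incoming and the third is outgoing. So there are two arcs exactly when the fourth is incoming and the fifth is outgoing, which is (\ref{critical}).

(3) Cyclic permutations and sign changes of $e_0,e_1,e_2$ respect adjacency and moves, and act transitively on active states. So we may take $\sigma=\sigma^0$. Its incoming critical faces are $X_{-+}$ and $Z_{--}$, and its outgoing critical faces are $X_{+-}$ and $Z_{-+}$. Neither of the first two is adjacent to either of the last two. The four moves are listed in table (\ref{table}) below.

Removing $X_{-+}$ or $Z_{--}$ cuts the incoming disc into two discs, one containing $Y_{--}$ and the other containing $Z_{++}$. Each of $X_{+-}$ and $Z_{-+}$ is adjacent to both $Y_{--}$ and $Z_{++}$, and is attached along two arcs. So it joins the two discs into one.
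\end{proof}

Being critical depends only on the status of the neighbors, so a face is critical for both adjacent tiles or for neither. The last column of the following table names a critical face of the new state, for later use.
\begin{equation}\label{table}
\begin{array}{c|c|c}
\text{move applied to }\sigma^0&\text{new state}&\text{a critical face}\\ \hline
X_{+-}&(-\id,\ -,\ \id)&Y_{++}\ \text{(outgoing)}\\
Z_{-+}&(\id,\ \id,\ +)&Z_{+-}\ \text{(outgoing)}\\
X_{-+}&(\id,\ +,\ \id)&Y_{-+}\ \text{(incoming)}\\
Z_{--}&(-\id,\ \id,\ +)&Z_{++}\ \text{(incoming)}
\end{array}
\end{equation}

Among the tiles containing a given cell of the tiling, exactly one has the property that all planes through the cell are outgoing for it. We call this tile the {\it source} of the cell. The cells with a given source are the cells of that tile which do not lie in its incoming disc. By Lemma \ref{states} (1), they form an acyclic relative complex over $\Z$. The source of any other cell of that tile is reached by crossing one or more planes against their co-orientation.

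\section{Proof of Theorem \ref{main}}

The proof rests on two propositions. The first produces totally geodesic surfaces whose Alexander modules have large Mahler measure. The second converts this Mahler measure into a large regulator.

\begin{prop}\label{mahler}
There is a constant $c_1>0$ with the following property. For every $R>0$, there are a closed oriented manifold $N$ covering $\Gamma\backslash\HH$, an embedded co-oriented surface $\Sigma\subset N$ covered by planes of the tiling, and a polynomial $q\in\Z[t]$ with coprime coefficients and $q(0)\neq0$, such that:
\begin{enumerate}
\item[(a)] $\sys(N)\geq R$, and distinct planes covering $\Sigma$ are at distance at least $R$;
\item[(b)] the infinite cyclic cover $\tilde N$ dual to $\Sigma$ is connected, and $q$ divides the order of the $\Q[t^{\pm1}]$-torsion submodule of $H_1(\tilde N;\Q)$;
\item[(c)] $m(q)\geq c_1\vol(N)$.
\end{enumerate}
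\end{prop}

We will bound the Mahler measure by a leading part, which is the torsion of a sutured manifold. For the analogous relation for $L^2$-torsion, and for sutured manifolds with nontrivial $L^2$-torsion, see \cite{BFH,Du}. The use of reflections to obtain a retraction goes back to Scott (\cite{Sc}).

\begin{proof}
{\bf Step 1: a handlebody.} We use three kinds of {\it pieces}. Each is a convex union of tiles with states, with some critical faces marked as {\it doors}. Incoming doors are called entrances and outgoing doors are called exits.
\begin{itemize}
\item A {\it plain piece} is one tile with an active state, with one entrance and one exit.
\item A {\it branching piece} consists of the four tiles around the edge $X_{+-}\cap Z_{-+}$ of a tile with state $\sigma^0$. Its entrance is the face $X_{-+}$ of this tile. Its two exits are the faces of the two neighboring tiles given in the first two rows of (\ref{table}).
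\item A {\it merging piece} consists of the four tiles around the edge $X_{-+}\cap Z_{--}$ of a tile with state $\sigma^0$. Its exit is the face $X_{+-}$ of this tile. Its two entrances are the faces of the two neighboring tiles given in the last two rows of (\ref{table}).
\end{itemize}
By the adjacency rule, no door of a branching or merging piece meets either of its two interior planes. So in all cases the doors are pairwise disjoint, and each is an entire face of the right-angled polyhedron formed by the piece.

Consider the directed graph whose vertices are the active states and whose edges are the moves at outgoing critical faces. Each vertex has two incoming and two outgoing edges, so the component of $\sigma^0$ is strongly connected. Every door of a branching or merging piece is an edge in this component. Hence any such exit can be joined to any such entrance by a chain of plain pieces, compatibly with types and moves.

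Using these chains, assemble $k-1$ branching pieces into a binary tree with one free entrance and $k$ free exits. Likewise assemble $k-1$ merging pieces into a tree with $k$ free entrances and one free exit. Join the $k$ exits to the $k$ entrances. Finally join the last exit to the first entrance, and call one door on this last chain the {\it main door}. The result is a compact hyperbolic manifold $V$ with convex, right-angled boundary. There are exactly $k$ directed paths from the main door to its next occurrence, and they form a basis of the free group $F=\pi_1(V)$.

The universal cover $\tilde V$ develops onto a convex union of tiles of $\HH$. We place a tile with state $\sigma^0$ at $P$, so that all states agree with those of Section \ref{tiling}, and $F<\Gamma$. Let $\Gamma_V$ be the group generated by the reflections in the faces of $\tilde V$, and call the mirrors of $\Gamma_V$ {\it walls}. Then $\Gamma_1=\Gamma_V\rtimes F$ has finite index in $\Gamma$. Let $r:\Gamma_1\to F$ be the retraction. The folding map $\HH\to\tilde V$ is $r$-equivariant and $1$-Lipschitz. The five edges of a door lie in walls perpendicular to it, so the whole plane through a door is folded onto that door.

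\medskip
{\bf Step 2: a cover and a surface.} By residual finiteness, there is a normal subgroup $K$ of finite index in $\Gamma$, contained in $\Gamma_1\cap\Gamma'$, with $\sys(K\backslash\HH)\geq2R$. Let $F'<F\cap K$ be a normal subgroup of $F$ of large finite index $\nu$. Put
$$G=K\cap r^{-1}(F'),\qquad N_0=G\backslash\HH,\qquad V'=F'\backslash\tilde V.$$
Then $G$ is normal in $\Gamma_1$, and $G\cap F=r(G)=F'$. The walls cut $N_0$ into {\it blocks}, and the folding map $N_0\to V'$ restricts to a homeomorphism on each block. In particular, the first homology of each block is a direct summand of $\Lambda=H_1(N_0;\Z)/\mathrm{Tor}$, and $b_1(N_0)\geq2$.

The number of blocks is $[\Gamma_V:\Gamma_V\cap K]$, which does not depend on $F'$. Let $B_1,\dots,B_b$ be the blocks in the $(\Gamma_1\cap\Gamma')$-orbit of the image of $\tilde V$. They carry the same states as $V'$, and make up at least $2^{-12}$ of all blocks. So
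\begin{equation}\label{volume}
\vol(N_0)\leq2^{12}\,b\,\nu\vol(V).
\end{equation}

Choose a spanning tree in the graph dual to the doors of $V'$. There are $(k-1)\nu+1$ doors outside this tree, while the number of doors within distance $R$ of a given one is bounded independently of $\nu$. So for large $\nu$, we can choose doors $\delta_1,\dots,\delta_b$ outside the tree at pairwise distance at least $R$. The copy of $\delta_i$ in $B_i$ extends to a closed embedded totally geodesic surface $\Sigma_i\subset N_0$, which is folded onto $\delta_i$. Let $\Sigma^0=\Sigma_1\cup\dots\cup\Sigma_b$, co-oriented as in Section \ref{tiling}, and let $\psi\in H^1(N_0;\Z)$ be its dual class. Some loop in $B_1$ crosses the copy of $\delta_1$ once and misses the copies of the other $\delta_i$, so $\psi$ is primitive.

Planes covering different $\Sigma_i$ are at distance at least $R$, since folding is $1$-Lipschitz. Two distinct planes covering the same $\Sigma_i$ have the form $\Pi$ and $h\Pi$ with $h\in K$. If $s\in\Gamma$ is the reflection in $\Pi$, then $shsh^{-1}$ lies in $K$, and its translation length is twice their distance. So they are also at distance at least $R$.

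\medskip
{\bf Step 3: the leading part of $\Delta_{N_0}$.} For a block $B$, let $\partial_-B$ be the union of the faces of $\partial B$ that are co-oriented into $B$, and put $\Delta_B=\tau(B,\partial_-B)$. The cells of $B$ outside $\partial_-B$ are exactly the cells whose source lies in $B$.

Give the tiles of the $\Lambda$-cover heights that increase by $1$ across each co-oriented plane, and give each cell the height of its source. We apply Lemma \ref{height} to $(B,\partial_-B)$. By the last paragraph of Section \ref{tiling}, the complex $C^0$ is a direct sum of acyclic complexes, one for each tile. So $\Delta_B\neq0$.

In particular $\chi(\partial_-B)=\chi(B)=\chi(\partial B)/2<0$, so $\partial_-B$ is neither empty nor all of $\partial B$. Thus $B$ is obtained from a collar of $\partial_-B$ by attaching $1$-handles and $2$-handles, and $\Delta_B\in\Z[\Lambda]$.

Now let $w\in H^1(N_0;\Z)$ be dual to the co-oriented walls, and let heights increase only across walls. For the chain complex of $N_0$, the complex $C^0$ is then the direct sum of the complexes of the pairs $(B,\partial_-B)$. Lemma \ref{height} and Theorem \ref{turaev} give $\Delta_{N_0}\neq0$ and
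\begin{equation}\label{product}
\lead_w\Delta_{N_0}=\prod_B\Delta_B.
\end{equation}

\medskip
{\bf Step 4: the blocks $B_i$.} Let $B$ be one of $B_1,\dots,B_b$. For a piece or door $Q$ of $B$, write $h_*(Q)=H_*(Q,Q\cap\partial_-B;\Z)$. A door $\delta$ is critical, so $h_*(\delta)$ is a copy of $\Z$ in degree $1$.

A piece $Q$ is acyclic relative to the union of its incoming boundary faces, entrances included. Indeed, filtering by the height of the source reduces this to the same statement for single tiles. So $h_*(Q)$ is free and concentrated in degree $1$, with a basis given by the entrances of $Q$.

We claim that each exit $\delta'$ of $Q$ has coefficient $\pm1$ on each entrance $\delta$ in this basis. Reverse the co-orientations of $\delta$, of $\delta'$, and of the interior plane of $Q$ that separates them, if there is one. In a tile on the path from $\delta$ to $\delta'$, this reverses one incoming and one outgoing critical face. In the two remaining tiles of a branching or merging piece, it reverses only their common face. This face is not critical, because by (\ref{critical}) the states in rows 1 and 3 of (\ref{table}) have no critical $Z$-face, and those in rows 2 and 4 have no critical $X$-face. By Lemma \ref{states}, the incoming faces of every tile still form a disc. So the argument of the previous paragraph applies again, and replacing $\delta$ by $\delta'$ gives another basis of $h_1(Q)$. This proves the claim.

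By the Mayer--Vietoris formula for torsion, $\Delta_B$ is the determinant of
$$\bigoplus_{\text{doors}}h_1(\delta)\otimes\Z[\Lambda]\longrightarrow\bigoplus_{\text{pieces}}h_1(Q)\otimes\Z[\Lambda].$$
Each door is an entrance of exactly one piece. So this matrix has the form $I-A'$, where $A'$ has an entry in $\pm\Lambda$ for each pair of an entrance and an exit of one piece, recording the holonomy along the path between them. Every directed cycle passes through a lift of the main door, so we can eliminate all other doors without changing the determinant.

Let $\mathcal G$ be the graph whose vertices are the $\nu$ lifts of the main door and whose edges are the lifts of the $k$ paths of Step 1. We have shown that $\Delta_B$ is a polynomial $\det(I-A)$ as in Lemma \ref{graph}, with its monomials regarded as elements of $H_1(\mathcal G;\Z)=H_1(B;\Z)$. This group is a direct summand both of $\Lambda$ and of the group of $1$-chains of $\mathcal G$. Therefore $\Delta_B$ is irreducible in $\Z[\Lambda]$, and $m(\Delta_B)\geq\nu$.

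Directed paths cross doors in the positive direction, so $\psi$ is positive on a simple directed cycle through a door contained in $\Sigma^0$. Since $\Delta_B$ also has a constant term, $\psi$ is not constant on its monomials.

\medskip
{\bf Step 5: specialization.} Choose a basis $(t,u_1,\dots,u_s)$ of $\Lambda$ with $\psi(t)=1$ and $\psi(u_i)=0$. Write $\Delta_{N_0}=D\cdot E$, where $D\in\Z[u_1^{\pm1},\dots,u_s^{\pm1}]$ is the greatest common divisor of the coefficients of the powers of $t$. By Step 4, none of the irreducible polynomials $\Delta_{B_i}$ divides $\lead_wD$. So by (\ref{product}) their product divides $\lead_wE$, and
$$m(E)\geq m(\lead_wE)\geq b\nu.$$

Take $p_1,\dots,p_s$ and $q$ from Lemma \ref{specialize} with $\theta=1/2$, and multiply $q$ by a power of $t$ so that it is a polynomial with $q(0)\neq0$. Let $N\to N_0$ be the abelian cover defined by reducing the exponent of $u_i$ modulo $p_i$ for each $i$, and let $\Sigma$ be the preimage of $\Sigma^0$. Then (a) holds by Step 2. By (\ref{volume}), (c) holds with $c_1=2^{-13}/\vol(V)$, which does not depend on $R$.

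A loop representing $t$ lifts to $N$, so $\tilde N$ is connected. The module $H_1(\tilde N;\C)$ is the direct sum of the twisted modules $H_1(N_0;\C[t^{\pm1}])$ over all characters of the deck group of $N\to N_0$. For each $\zeta$ as in Lemma \ref{specialize}, we have $\Delta_{N_0}(t,\zeta)\neq0$. By Theorem \ref{turaev}, the corresponding summand is torsion, with order divisible by $E(t,\zeta)$. This proves (b).
\end{proof}

\begin{prop}\label{doubling}
Let $M$ be a closed oriented hyperbolic $3$-manifold with $\pi_1(M)$ commensurable with $\Gamma$, and put $d=[\Gamma:\Gamma\cap\pi_1(M)]$. Let $R,N,\Sigma,q$ be as in Proposition \ref{mahler}. Then there are a constant $C$, finite covers $M_n$ of $M$, and subgroups $L_n<H^1(M_n;\Z)$, such that for all $n\geq1$:
\begin{enumerate}
\item $\sys(M_n)\geq R$ and $n\vol(N)\leq\vol(M_n)\leq2d\,n\vol(N)+C$;
\item $\Reg(M_n)\geq C^{-1}e^{n\,m(q)}\covol(L_n)$;
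\item $g(M_n)\geq C^{-1}e^{n\,m(q)/\deg q}$.
\end{enumerate}
\end{prop}

\begin{proof}
The cover $\tilde N$ is a union of copies of $N$ cut along $\Sigma$. Let $S_i=t^iS_0$ be the copies of $\Sigma$ between them, and let $N_{[i,j]}$ be the compact region between $S_i$ and $S_j$. By (b), $H_1(\tilde N;\Q)$ has a submodule $U$ of order $q$. Its dimension is $a=\deg q$, which is positive since $m(q)>0$.

As $U$ is finite-dimensional, it is carried by some $N_{[-j,j]}$. As $tU=U$, it is also carried by each of $N_{[-2j,0]}$ and $N_{[0,2j]}$. By the Mayer--Vietoris sequence, it is carried by $S_0$. Choose a column $\gamma=(\gamma_1,\dots,\gamma_a)$ of integral $1$-cycles on $S_0$ that represent a basis of $U$. Then $t\gamma=T\gamma$ in homology, for a rational matrix $T$ whose characteristic polynomial is proportional to $q$.

Choose $p$ so large that $N_{[0,1]}$ lies in one component of $N_{[-p,p]}$, and the relations $t\gamma=T\gamma$ already hold in the rational homology of that component. Let $W_n$ be the component of $N_{[-p,n+p]}$ containing $N_{[0,n]}$. In $H_1(W_n;\Q)$, the classes $\gamma_i$ are independent and
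\begin{equation}\label{relation}
t^n\gamma=T^n\gamma.
\end{equation}

The boundary of $W_n$ is covered by planes of the tiling, so the double $DW_n$ is a closed oriented hyperbolic manifold whose fundamental group lies in $\Gamma$. A closed geodesic of $DW_n$ either lies in one copy of $W_n$, or contains an arc that lifts to a segment between two distinct planes covering $\Sigma$. By (a), $\sys(DW_n)\geq R$. Let $M_n$ be the manifold with fundamental group $\pi_1(DW_n)\cap\pi_1(M)$. It covers $M$, and it covers $DW_n$ with degree at most $d$. This gives (1).

Take the full preimages in $M_n$ of the $2a$ cycles $\gamma_i$ and $t^n\gamma_i$. Evaluation on them defines a linear map
$$\rho:H^1(M_n;\mathbb R)\to\mathbb R^a\oplus\mathbb R^a.$$
The lengths of these cycles are bounded, so by (\ref{norms}) we have $\|\rho\|\leq C_1$, with $C_1$ independent of $n$. The double retracts to $W_n$, and the transfer to $M_n$ is injective on rational homology. So the only linear relations among these cycles are (\ref{relation}), and the image of $\rho$ is $\{(\xi,T^n\xi):\xi\in\mathbb R^a\}$.

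Hence the lattice $\Omega_n=\rho(H^1(M_n;\Z))$ has a basis given by the columns of an integer matrix $\binom{J}{T^nJ}$, with $\det J\neq0$. Consider
$$f(x)=\det(xJ-T^nJ)=\det J\cdot\det(xI-T^n)\in\Z[x].$$
Define $q_n$ by $q_n(x^n)=\prod_{\eta^n=1}q(\eta x)$. It has integer coefficients, which are coprime by Gauss's lemma, and $m(q_n)=n\,m(q)$. It has the same roots as $f$, with multiplicity, so $f$ is an integer multiple of $q_n$. Thus $|f(x)|\geq e^{n\,m(q)}$ at some point of the unit circle. Expanding by rows writes $f(x)$ as a sum of $2^a$ maximal minors of $\binom{J}{T^nJ}$, each multiplied by a sign and a power of $x$. Every such minor has absolute value at most $\covol(\Omega_n)$. Therefore
\begin{equation}\label{image}
\covol(\Omega_n)\geq2^{-a}e^{n\,m(q)}.
\end{equation}

Let $L_n$ be the kernel of $\rho$ in $H^1(M_n;\Z)$. The regulator is the product of $\covol(L_n)$ and the covolume of the projection of $H^1(M_n;\Z)$ to $L_n^\perp$. The map $\rho$ takes this projection isomorphically onto $\Omega_n$. So $\Reg(M_n)\geq C_1^{-a}\covol(\Omega_n)\covol(L_n)$, and (2) follows from (\ref{image}).

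Finally, take surfaces of genus at most $g(M_n)$ that span $H_2(M_n;\Q)$. By (\ref{norms}), their dual classes are mapped to vectors of $\Omega_n$ of length at most $C_2\,g(M_n)$, with $C_2$ independent of $n$. Some $a$ of these vectors are independent. Hadamard's inequality gives $(C_2\,g(M_n))^a\geq\covol(\Omega_n)$, and (3) follows.
\end{proof}

It remains to combine the two propositions.

\begin{proof}[Proof of Theorem \ref{main}]
Conjugate $\pi_1(M)$ so that it is commensurable with $\Gamma$. Let $c_1$ and $d$ be as above, and put $c=c_1/(5d)$. Let $R_0$ be given by Lemma \ref{sublattice} for $\epsilon=c$. For $j\geq1$, apply Propositions \ref{mahler} and \ref{doubling} with $R=\max\{j,R_0\}$. Since $m(q)\geq c_1\vol(N)$, we get
$$\liminf_{n\to\infty}\frac{\log\Reg(M_n)}{\vol(M_n)}\geq\frac{c_1}{2d}-c>c,\qquad\liminf_{n\to\infty}\frac{\log g(M_n)}{\vol(M_n)}\geq\frac{c_1}{2d\deg q}>0.$$
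Moreover $\omega(\vol(M_n))\to\infty$. So for all large $n$, the cover $M_n$ has systole at least $j$ and satisfies inequalities (2) and (3) of the theorem. We take one such cover as the $j$-th term of the sequence.
\end{proof}

\begin{proof}[Proof of Corollary \ref{every}]
Let $M=\Gamma'\backslash\HH$. The previous proof gives $\kappa>0$ and finite covers $M_n$ of $M$ with $\vol(M_n)\to\infty$ and $g(M_n)\geq e^{\kappa\vol(M_n)}$.

Given any closed oriented hyperbolic $3$-manifold and any $j$, pass to a finite cover with systole at least $j$. By Liu and Sun (\cite{LS}), a closed oriented hyperbolic $3$-manifold has a finite cover admitting a degree one map to any prescribed closed oriented $3$-manifold. So there are a further finite cover $M'$ and a degree one map $M'\to M$. This map is surjective on fundamental groups, so the pullback $M_n'$ of $M_n$ is a connected cover of $M'$, and $M_n'\to M_n$ has degree one.

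A degree one map is surjective on homology, so $g(M_n')\geq g(M_n)$. The ratio $\vol(M_n')/\vol(M_n)$ does not depend on $n$. Hence for large $n$, the cover $M_n'$ satisfies inequality (3) and has systole at least $j$.
\end{proof}

\end{document}
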